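\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Complex one-frequency cocycles without analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
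Over any irrational rotation and in any dimension, we prove that the complex
cocycles with dominated or trivial Oseledets filtration contain a dense open
set in $C^r$ for each $0\le r\le\infty$, and also in Gevrey and
quasi-analytic classes. Avila, Jitomirskaya and Sadel proved this for analytic
cocycles. For $r>1/2$ the property is also prevalent, and any gap in the
Lyapunov spectrum of a given cocycle can be made dominated by a small smooth
perturbation, even where the exponents are discontinuous. Whether the trivial
alternative is needed depends on arithmetic: dominated splittings into lines
are dense in $C^1$ exactly when the frequency is not of bounded type, and in
$C^\infty$ exactly when it is Liouville.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A linear cocycle can separate directions in two senses. The Oseledets Theorem
separates them by asymptotic growth rates, along almost every orbit and with
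no uniform control of angles. A {\it dominated} splitting separates them along
every orbit and in bounded time, which is why it survives perturbation.
Following a proposal of Ma\~n\'e \cite{M}, Bochi and Viana \cite{BV} showed
that the two notions agree for generic continuous cocycles: unless all
Lyapunov exponents coincide, the Oseledets splitting is dominated.

Their proof depends on the freedom of $C^0$ perturbations. At the other end of
the scale of regularity, Avila, Jitomirskaya and Sadel \cite{AJS} obtained the
same alternative, on a dense {\it open} set, for analytic complex cocycles
over an irrational rotation. That proof moves the phase into the complex plane
and uses the continuity of the exponents.

Between the two ends neither mechanism is available. A smooth cocycle has no
complex phases, and its exponents may collapse under a $C^\infty$-small
perturbation \cite{WY}. We will see that the alternative nevertheless holds on
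a dense open set across the scale.

\subsection{Domination in every regularity}

Let $\T=\R/\Z$ and $\alpha\in\R\setminus\Q$. A continuous map $A$ from $\T$ to
the $d\times d$ complex matrices defines a cocycle $(\alpha,A)$, with iterates
$A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$. Its Lyapunov exponents
$L_1\ge\dots\ge L_d\ge-\infty$ satisfy
$$
L^k:=L_1+\dots+L_k=\lim_{n\to\infty}\frac1n\int_\T\ln\|\Lambda^kA_n(x)\|\,dx .
$$
The cocycle is {\bf $k$-dominated} if there are a continuous invariant
splitting $\C^d=E^+_x\oplus E^-_x$ with $\dim E^+_x=k$, and some $n\ge1$, such
that $\|A_n(x)v^+\|>\|A_n(x)v^-\|$ for all $x$ and all unit vectors
$v^\pm\in E^\pm_x$. This condition is open in $C^0$, and it implies
$L_k>L_{k+1}$. The Oseledets filtration is {\it trivial} if $L_1=L_d$.
Otherwise it is {\it dominated} if the cocycle is $k$-dominated whenever
$L_k>L_{k+1}$.

We write $C^{n,\theta}$, $0<\theta\le1$, for the full H\"older spaces. For
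non-integer $r=n+\theta$, the symbol $C^r$ denotes the closure of $C^\infty$
in $C^{n,\theta}$. A {\it weight} is a concave increasing function $w$ on
$[0,\infty)$ with $w(0)=0$, $w(t)=o(t)$ at infinity, and $w(t)\ge\ln t$ for
large $t$. Let $\cG_w$ be the Banach algebra with norm
$$
\|A\|_w=\sum_{j\in\Z}\|\hat A(j)\|e^{w(|j|)} .
$$
The weights $ht^\rho$, $0<\rho<1$, give the Gevrey classes, and weights
growing like $t/\ln t$ give quasi-analytic classes.

\begin{thm}\label{main}
Let $\alpha\in\R\setminus\Q$, and let $\cB$ be one of the following spaces of
$d\times d$ complex cocycles:
\begin{enumerate}[{\rm(i)}]
\item $C^r$, with $0\le r\le\infty$;
\item $C^{n,\theta}$, with $n+\theta>1/2$;
\item $\cG_w$, with $w$ any weight.
\end{enumerate}
Then the cocycles with trivial or dominated Oseledets filtration contain a
dense open set $\cV\subset\cB$, on which the multiplicities of the exponents
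are locally constant.
\end{thm}

\subsection{Gaps, arithmetic and domination}

A {\it residual} subset of $C^r$ with this alternative can be obtained from
\cite{AJS} by analytic approximation at the continuity points of the
exponents. To obtain an open set one has to deal with the discontinuity
points, where approximation may destroy the gap. The next result applies to
them as well.

\begin{thm}\label{thm-gap}
Let $\alpha\in\R\setminus\Q$, let $A$ be H\"older continuous with exponent
greater than $1/2$, and suppose that $L_k(\alpha,A)>L_{k+1}(\alpha,A)$. Then
$(\alpha,A+P)$ is $k$-dominated for some trigonometric polynomials $P$ that
are arbitrarily small in $C^\infty$. If $A\in\cG_w$, they can be taken
arbitrarily small in $\cG_w$.
\end{thm}

It comes from a probabilistic statement, which shows that the alternative is
also prevalent in the sense of \cite{HSY}.

\begin{thm}\label{thm-prev}
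Let $\alpha$ and $\cB$ be as in Theorem~\ref{main}, with $r>1/2$ in case
{\rm(i)}. There is a Gaussian Fourier series $X$, almost surely in $\cB$, such
that for every $A\in\cB$ the Oseledets filtration of $(\alpha,A+X)$ is almost
surely trivial or dominated.
\end{thm}

A footnote in \cite{AJS} asks whether trivial filtrations can fill an open set
of analytic cocycles. In $C^r$ the answer depends on $\alpha$. Call a cocycle
{\bf totally dominated} if it is $k$-dominated for all $1\le k<d$, so that its
spectrum is simple. Let $\|\cdot\|_\T$ be the distance to $\Z$, and define
$S(x)$ by
\begin{equation}\label{model}
S(x)e_j=e_{j+1}\quad(1\le j<d),\qquad S(x)e_d=e^{2\pi ix}e_1 .
\end{equation}

\begin{thm}\label{thm-arith}
Let $\alpha\in\R\setminus\Q$ and $d\ge2$.
\begin{enumerate}[{\rm(a)}]
\item Totally dominated cocycles are open and dense in $C^r$ in each of these
cases:
\begin{itemize}
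\item $0\le r<1$;
\item $r=1$ and $\liminf_{n\to\infty}n\|n\alpha\|_\T=0$;
\item $1<r<\infty$ and $\liminf_{n\to\infty}n^r(\ln n)\|n\alpha\|_\T=0$;
\item $r=\infty$ and $\alpha$ is Liouville.
\end{itemize}
\item Suppose that $\inf_{n\ge1}n^\tau\|n\alpha\|_\T>0$, and that either
$r>\tau$, or $r=\tau$ is an integer. Then every cocycle in a
$C^r$-neighborhood of $S$ has trivial Oseledets filtration.
\end{enumerate}
In particular, total domination is dense in $C^1$ if and only if $\alpha$ is
not of bounded type, and in $C^\infty$ if and only if $\alpha$ is Liouville.
\end{thm}

The obstruction in (b) requires the determinant to wind. For $\SL(2,\C)$ it is
therefore absent.

\begin{cor}\label{cor-sl}
For every $\alpha\in\R\setminus\Q$ and $0\le r\le\infty$, uniform
hyperbolicity is open and dense in $C^r(\T,\SL(2,\C))$.
\end{cor}

Two borderline questions remain. We do not decide Theorem~\ref{main} for the
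full spaces $C^{0,\theta}$ with $\theta\le1/2$; Appendix~\ref{app} shows that
Theorem~\ref{thm-gap} is false for $\theta\le1/10$. Also, for a given
$\alpha$, Theorem~\ref{thm-arith} may leave one value of $r\in(1,\infty)$
undecided, namely the Diophantine exponent of $\alpha$.

The analytic theory of \cite{AJS} builds on the case of $\SL(2,\C)$ in
\cite{Av1}. Its main theorem fails on tori of higher dimension \cite{DK}. For
real cocycles, denseness of domination in $C^0$ was studied in \cite{ABD,Bo}.
The closest smooth result is the recent theorem of Wang and Xu \cite{WX}:
uniform hyperbolicity is $C^r$-dense, for $r=1,2,\dots,\infty$, among
$\SL(2,\R)$-cocycles homotopic to a constant. They also approximate a cocycle
with positive exponent by uniformly hyperbolic ones. Their method is an
inductive elimination of critical points, based on monotonicity of the action
on the real projective line.

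Our proof of Theorems~\ref{thm-gap} and~\ref{thm-prev} works in any dimension
and needs no induction on scales. It uses negative moments, in the spirit of
the a priori bound of Aizenman and Molchanov \cite{AM}, and subharmonicity in
the perturbation, as in \cite{H,Av2}. The Denjoy--Koksma inequality is applied
to short blocks, as it is in \cite{WX}. Theorem~\ref{thm-arith}(a) uses almost
invariant metrics. These appear in the continuous setting in \cite{BN}, and in
\cite{IM} they are shown to characterize analytic almost reducibility. We need
to control the size of the conjugacy, and give the argument in full. Part (b)
combines R\"ussmann's estimate \cite{R} and the smoothing method of Moser and
Zehnder \cite{Z} with a martingale bound, which reaches the endpoint $r=\tau$.

\section{A Gaussian argument}

The idea of this section is a count of dimensions. Two long products cancel
when a certain complex number vanishes. This is two real conditions, while a
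$\theta$-H\"older curve has dimension at most $1/\theta$. So for $\theta>1/2$
a random perturbation should prevent cancellations at all phases at once.

From now on $\alpha\in(0,1)$ is irrational and is dropped from the notation.
The fraction $p/q$ runs over its continued fraction approximants, and $p'/q'$
is the next approximant. Unless stated otherwise, $o(\cdot)$ refers to
$q\to\infty$. We have $1/(2q')<|q\alpha-p|<1/q'$. An orbit segment of length
$q$ is $1/(2q)$-separated and comes within $2/q$ of every point. By the
Denjoy--Koksma inequality, the sum of $f$ over such a segment differs from
$q\int f$ by at most the variation of $f$.

Each $L^k$ is upper semicontinuous on $C^0$ and subharmonic along complex
lines. By unique ergodicity \cite{F}, if $B$ is a continuous invertible
cocycle and $\epsilon>0$, there is $C$ such that
\begin{equation}\label{upper}
\|\tilde B_n(x)\|\le Ce^{(L_1(B)+\epsilon)n}
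\end{equation}
for all $x$, all $n\ge0$ and all $\tilde B$ in a $C^0$-neighborhood of $B$.

A {\it Gaussian matrix} has independent standard complex Gaussian entries.
Given a weight $w$ and independent $d\times d$ Gaussian matrices $\Xi_j$, put
$$
X_w(x)=\sum_{j\in\Z}e^{-3w(|j|)}\,\Xi_j\,e^{2\pi ijx}.
$$
Since $\E\|X_w\|_w<\infty$, almost surely $X_w\in\cG_w\subset C^1$. In this
section $0<s<2$, and constants may depend on $s$ and $d$.

\begin{lemma}\label{lem-poly}
Let $f$ be a polynomial in $\nu$ independent standard complex Gaussians, of
degree at most $D\ge1$ in each. If $c\ne0$ is one of its coefficients, then
$\E|f|^{-s/D}\le C^\nu|c|^{-s/D}$.
\end{lemma}

\begin{proof}
Since $s<2$, we have $\E|\xi-z|^{-s}\le C\max(1,|z|)^{-s}$. If $\nu=1$ and
$f=a\prod(\xi-z_j)$, then $|c|\le2^D|a|\prod\max(1,|z_j|)$, and the claim
follows from H\"older's inequality. In general, apply this to the last
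variable, using the coefficient in which $c$ occurs. That coefficient is a
polynomial in the other variables, so we can continue by induction.
\end{proof}

\begin{lemma}\label{lem-one}
Let $M,M'$ be nonzero operators on $\Lambda^k\C^d$, let $Z$ be a fixed matrix,
$\Xi$ a Gaussian matrix, and $\beta>0$. Then
$$
\E\|M\,\Lambda^k(Z+\beta\Xi)\,M'\|^{-s}\le C\big(\beta^k\|M\|\|M'\|\big)^{-s}.
$$
\end{lemma}

\begin{proof}
By the singular value decomposition there are unit vectors $u,v$ such that
$\|MQM'\|\ge\|M\|\|M'\||u^*Qv|$ for every $Q$. The polynomial
$u^*\Lambda^k(Z+\beta\Xi)v$ has degree at most one in each entry of $\Xi$. Its
part of degree $k$ is $\beta^k\sum_{I,I'}\bar u_Iv_{I'}\det\Xi_{II'}$.
Different minors share no monomial, so some coefficient has modulus at least
$\beta^k/\binom dk$. Apply Lemma~\ref{lem-poly}.
\end{proof}

\begin{lemma}\label{lem-inv}
If $A\in C^{0,\theta}$ with $\theta>1/2$, then almost surely $A+X_w$ is
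invertible at every point.
\end{lemma}

\begin{proof}
Choose $s$ and $a$ with $1/s<a<\theta$. By Lemma~\ref{lem-one} with $k=d$, the
probability that $|\det(A+X_w)|<2^{-an}$ somewhere on $2^{-n}\Z$ is
$O(2^{n(1-sa)})$. So almost surely this happens for only finitely many $n$.
Between grid points the determinant varies by $O(2^{-\theta n})$.
\end{proof}

Let $B=\Lambda^k(A+X_w)$. If we mark $J$ of the times $0,\dots,n-1$ as
{\it cuts}, we can write
$$
B_n(x)=M_JQ_JM_{J-1}\cdots Q_1M_0 .
$$
Here the $Q_j$ are the factors at the cuts, and the {\it blocks} $M_j$ are the
remaining, possibly empty, products. Put $\Pi=\prod_j\|M_j\|$.

\begin{lemma}\label{lem-cuts}
For every $x$, every $n\le q$ and every choice of $J$ cuts,
$$
\E\big(\Pi/\|B_n(x)\|\big)^s\le\big(Ce^{9ksw(q)}\big)^J .
$$
\end{lemma}

\begin{proof}
Consider one entry of $X_w$ at the points $x+a\alpha$, $0\le a<q$. As a
quadratic form, its covariance matrix is at least $e^{-6w(3q)}$ times the
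matrix $(f((a-b)\alpha))_{a,b}$, where
$$
f(y)=\sum_{|j|<3q}\Big(1-\frac{|j|}{3q}\Big)e^{2\pi ijy}
\le\frac1{12q\|y\|_\T^2}
$$
is the Fej\'er kernel. The diagonal entries of this matrix equal $3q$. By
separation, the other entries of a row add up to at most
$\frac{2q}3\sum j^{-2}<2q$. Thus the covariance is at least $\beta^2$ times the
identity, where $\beta=e^{-9w(q)}$.

The matrices $(A+X_w)(x+a\alpha)$ therefore have the joint law of
$Z_a+\beta\Xi'_a$, where the $\Xi'_a$ are Gaussian matrices independent of one
another and of the family $(Z_a)$. Condition on everything except the $\Xi'_a$
at the cuts. This fixes the blocks. Now integrate over the cuts one at a time,
starting from the last, using Lemma~\ref{lem-one}.
\end{proof}

So each cut costs about $w(q)$ in the logarithm of the norm, and we can afford
blocks whose length is a large multiple of $w(q)$. We say that an invertible
cocycle $B$ is {\bf $w$-even} if for every $K\ge1$, with
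$\ell=\lceil Kw(q)\rceil$,
\begin{equation}\label{even}
\sup_x\sum_{j=0}^{q-1}\big(\ell L_1(B)-\ln\|B_\ell(x+j\alpha)\|\big)^+=o(q\ell).
\end{equation}

\begin{thm}\label{thm-random}
Let $A\in C^{0,\theta}$ with $\theta>1/2$. Suppose that almost surely all the
cocycles $\Lambda^k(A+X_w)$ are $w$-even. Then almost surely $A+X_w$ is
$k$-dominated for every $k$ with $L_k(A+X_w)>L_{k+1}(A+X_w)$.
\end{thm}

\begin{proof}
Fix $k$, and let $B=\Lambda^k(A+X_w)$ and $L=L_1(B)$. We first show that almost
surely
\begin{equation}\label{uniform}
\sup_x\max_{n\le q}\big|\ln\|B_n(x)\|-nL\big|=o(q).
\end{equation}
The upper bound is \eqref{upper}. For the lower bound fix $a>0$. Choose $s<2$
and $b$ with $a/\theta<b<sa$, and then $K$ with $9ks/K<sa-b$. Let
$\ell=\lceil Kw(q)\rceil$, so that $\ell\to\infty$ and $\ell=o(q)$.

Let $y$ run over $\lceil e^{bq}\rceil$ equally spaced points, let $n\le q$, and
let the cuts form any residue class modulo $\ell+1$. There are $e^{bq+o(q)}$
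choices, and always $J\le q/\ell+1$. By Lemma~\ref{lem-cuts} and Markov's
inequality,
$$
\|B_n(y)\|\ge e^{-aq}\,\Pi
$$
for all these choices, outside an event of probability at most
$e^{(b+9ks/K-sa+o(1))q}$. By Borel--Cantelli, almost surely this inequality
holds for all choices once $q$ is large.

Given $y$ and $n$, average \eqref{even} over the residue classes. For one of
them the blocks of length $\ell$ satisfy
$\sum(\ell L-\ln\|M_j\|)^+=o(q)$. The two end blocks have norm at least
$e^{-O(\ell)}$, since $B$ is invertible. Hence $\ln\Pi\ge nL-o(q)$, and
$\|B_n(y)\|\ge e^{nL-aq-o(q)}$.

For arbitrary $x$, let $y$ be the nearest grid point. Telescoping and
\eqref{upper} give $\|B_n(x)-B_n(y)\|\le e^{nL-\theta bq+o(q)}$, which is
negligible because $\theta b>a$. Letting $a\to0$ along a sequence proves
\eqref{uniform}.

Now suppose that $\gamma=L_k-L_{k+1}>0$ for $A+X_w$. Let $n=\lfloor q/2\rfloor$
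and $\rho=e^{-\gamma n/3}$, and write $\sigma_1\ge\sigma_2\ge\cdots$ for
singular values. By \eqref{uniform} for $k-1$, $k$ and $k+1$, we have for large
$q$ and all $x$
$$
\sigma_2(B_n(x))\le\rho^2\sigma_1(B_n(x)),\qquad
\|B_{2n}(x)\|\ge4\rho\,\|B_n(x+n\alpha)\|\|B_n(x)\| .
$$
By \cite[Lemma 3.2]{AJS}, these inequalities with $\rho\le1/4$ imply that $B$
is $1$-dominated. Equivalently \cite{BG}, $A+X_w$ is $k$-dominated.
\end{proof}

\section{Growth of short blocks}

We now verify \eqref{even}. The first lemma covers all our spaces except
$C^\infty$.

\begin{lemma}\label{lem-even}
Let $w$ be a weight and $0<c\le1$. Every invertible $B$ with
$\|B\|_{cw}<\infty$ is $w$-even.
\end{lemma}

\begin{proof}
Normalize $L_1(B)=0$, and put $v=cw$. Fix $K$ and $0<\eta<1$. Let
$N=\lceil\eta q\rceil$, and let $P$ be the Fourier sum of $B$ of degree $N$.
Then $\|B-P\|_{C^0}=O(e^{-v(N)})$. Put $t_N=v(N)/(2\pi N)$, which tends to
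zero. By concavity, $2\pi|j|t_N\le v(|j|)$ for $|j|\le N$. So by dominated
convergence $P(x+it)-B(x)\to0$, uniformly in $x$ and $|t|\le t_N$.

By \eqref{upper}, $\|P_\ell\|\le e^{o(\ell)}$ on this strip, and
$\|B_\ell-P_\ell\|_{C^0}\le e^{o(\ell)-v(N)}$. The $j$-th Fourier coefficient
of $P_\ell$ is then at most $e^{o(\ell)-|j|v(N)/N}$. Let $Q$ be the Fourier sum
of $P_\ell$ of degree $DN$, where $D=\lceil1+1/c\rceil$. Since
$N\le e^{v(N)/c}$ and $v(N)\ge c\eta w(q)$, we obtain for large $q$
$$
\|B_\ell-Q\|_{C^0}\le e^{o(\ell)-v(N)}\le e^{-2\eta'\ell},
\qquad\eta'=\frac{c\eta}{4K}.
$$

Let $Z=\{x:\tr Q(x)^*Q(x)<e^{-2\eta'\ell}\}$. On $Z$ we have
$\|B_\ell\|\le2e^{-\eta'\ell}$, so $|Z|\to0$ by the subadditive ergodic
theorem. The set $Z$ has at most $4DN$ boundary points. By Denjoy--Koksma,
each orbit segment of length $q$ visits it at most $(4D\eta+o(1))q$ times.
Outside $Z$ we have $\|B_\ell\|\ge e^{-\eta\ell}$, and everywhere
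$\|B_\ell\|\ge e^{-C\ell}$. Thus the sum in \eqref{even} is at most
$(\eta+4CD\eta+o(1))q\ell$, and $\eta$ was arbitrary.
\end{proof}

A $C^\infty$ cocycle may be much rougher than a prescribed smooth noise, and
then Lemma~\ref{lem-even} does not apply. Instead we use the noise to get a
rate in \eqref{upper}. This is needed only for prevalence in $C^\infty$.

\begin{lemma}\label{lem-smooth}
There is a weight $w$, depending only on $\alpha$, such that
$w(t)/\ln t\to\infty$ and, for every $A\in C^1$ and every $k$, the cocycle
$B=\Lambda^k(A+X_w)$ is almost surely $w$-even.
\end{lemma}

\begin{proof}
Write $L=L_1(B)$. We first find a decreasing sequence $\delta_n\to0$,
depending only on $\alpha$, such that for any weight $w(t)=O(t^{1/5})$, almost
surely
\begin{equation}\label{rate}
\sup_x\ln\|B_n(x)\|\le nL+O(n\delta_n).
\end{equation}
Constants implied by $O(\cdot)$ may depend on the realization of $X_w$.

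Let $\psi(x)=\exp(-(x(1-x))^{-1/2})$ on $(0,1)$, extended by zero. Then
$\ln\psi$ is integrable on $(0,1)$, and
$|\hat\psi(\xi)|\le Ce^{-c|\xi|^{1/3}}$. For $N=2,4,8,\dots$ let $\psi_N$ be
the periodization of $\psi(Nx)$. Choose $\beta>0$ so that the numbers
$a_j=\beta\hat\psi_N(j)e^{3w(|j|)}$ satisfy $\sum|a_j|^2=1$. Then
$|\ln\beta|\le C\sqrt N$. Moreover $X_w=Z+\beta\psi_N\Xi$, where the Gaussian
matrix $\Xi=\sum\bar a_j\Xi_j$ is independent of $Z$.

Condition on $Z$, and cut $B_n(x)$ at the visits $x_1,\dots,x_J$ of the orbit
to $I=(0,1/N)$. The blocks do not depend on $\Xi$. As a polynomial in $\Xi$,
the matrix $B_n(x)$ has degree at most $J$ in each entry. Its homogeneous part
of degree $kJ$ is $\prod_j(\beta\psi_N(x_j))^k$ times
$$
H(\Xi)=M_J(\Lambda^k\Xi)M_{J-1}\cdots(\Lambda^k\Xi)M_0 .
$$

Suppose $J\ge1$. We claim that $H$ has a coefficient of size at least
$C^{-J}\Pi$. Evaluate it at $\Theta_1\Theta_2^T$, where $\Theta_1,\Theta_2$ are
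independent $d\times k$ Gaussian matrices. Then
$\Lambda^k(\Theta_1\Theta_2^T)=v_1v_2^T$ has rank one, so
$$
\|H\|=\|M_Jv_1\|\,\|v_2^TM_0\|\prod_{0<j<J}|v_2^TM_jv_1| .
$$
By Lemma~\ref{lem-poly}, the factor containing $M_j$ has expected logarithm at
least $\ln\|M_j\|-C$. By homogeneity,
$\sup_{\|\Xi\|=1}\|H(\Xi)\|\ge C^{-J}\Pi$. There are at most $C^J$ monomials,
so the claim follows. Now Lemma~\ref{lem-poly} with $s=1$ and $D=J$, together
with $\ln^+y\le Jy^{1/J}$, gives
\begin{equation}\label{herman}
\E\ln^+\frac\Pi{\|B_n(x)\|}\le CJ+k\sum_{j=1}^J|\ln(\beta\psi_N(x_j))| .
\end{equation}
This also holds for $J=0$.

For $x\in I$, let $f_N(x)$ be the logarithm of the norm of the block between
$x$ and its first return to $I$. Put $f_N=0$ outside $I$, and let $R_N$ be the
largest return time. Then $\ln\Pi=\sum_{j<n}f_N(x+j\alpha)+O(R_N)$. Integrate
\eqref{herman} in $x$, divide by $n$, and apply Fatou's lemma:
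$$
\E\Big(\int f_N-L\Big)^+\le CN^{-1/2}.
$$
As $N$ runs over powers of two, almost surely $\int f_N\le L+O(N^{-1/4})$.

The return time is constant on each of at most three subintervals of $I$, so
$f_N$ has variation at most $e^{O(R_N)}$. Let $D_n\ge1/n$ be the discrepancy of
an orbit segment of length $n$. Since $\ln\|B_n\|\le\ln\Pi+O(J)$, Koksma's
inequality gives
$$
\tfrac1n\ln\|B_n(x)\|\le L+O(N^{-1/4})+e^{O(R_N)}D_n .
$$
Let $N=N(n)\to\infty$ so slowly that $R_N/|\ln D_n|\to0$. Then \eqref{rate}
holds for any decreasing majorant $\delta_n\to0$ of $N(n)^{-1/4}+D_n^{1/2}$.

Take $w(t)=\sum_{j\ge0}\ln(1+t/T_j)$. If $T_j$ grows fast enough, then
$w(t)=O(t^{1/5})$ and $w(t)\delta_{\lceil\ln t\rceil}=o(\ln t)$ at infinity,
while $w(t)/\ln t\to\infty$. Normalize $L=0$. By \eqref{rate},
$\|B_n\|\le q^{o(1)}$ for all $n\le\ell$, so $B_\ell$ has Lipschitz constant at
most $q^{o(1)}$. Since $\int\ln\|B_\ell\|\ge0$, the set where
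$\|B_\ell\|<q^{-1/2}$ has measure $o(1)$. The function
$(1-q^{1/2}\|B_\ell\|)^+$ therefore has integral $o(1)$ and variation $o(q)$.
By Denjoy--Koksma, $\|B_\ell\|\ge\frac12q^{-1/2}$ at all but $o(q)$ points of
any orbit segment of length $q$. As $\ln q=o(\ell)$ and $B$ is invertible,
\eqref{even} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-prev}]
Suppose that $A\in C^{0,\theta}$ with $\theta>1/2$, and that
$\|A\|_{cw}<\infty$ for some $0<c\le1$. Then almost surely
$\|\Lambda^k(A+X_w)\|_{cw}<\infty$. By Lemmas~\ref{lem-inv}
and~\ref{lem-even}, Theorem~\ref{thm-random} applies. This settles
$\cB=\cG_w$.

By Bernstein's theorem, $\sum\|\hat A(j)\||j|^a<\infty$ for $0<a<\theta-1/2$.
So the same argument applies to every $A\in C^{0,\theta}$, with
$w(t)=R\ln(1+t)$ and any $R\ge1$. Taking $R$ large settles all the spaces of
finite smoothness. For $C^\infty$, use the weight of Lemma~\ref{lem-smooth}.
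\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-gap}]
Let $v(t)=R\ln(1+t)$, or $v=Rw$ if $A\in\cG_w$, where $R\ge1$ is arbitrary. As
we just saw, Theorem~\ref{thm-random} applies to $X=X_v$. By upper
semicontinuity, if $\epsilon$ is small and $\|X\|_v<\epsilon$, then
$$
L^{k-1}(A+X)+L^{k+1}(A+X)<2L^k(A).
$$
For each such $X$, subharmonicity gives $L^k(A+e^{it}X)\ge L^k(A)$ on a set of
$t$ of positive measure. The law of $X$ is invariant under multiplication by
$e^{it}$ and gives positive mass to each ball about $0$. So with positive
probability $\|X\|_v<\epsilon$ and $L^k(A+X)\ge L^k(A)$. On this event
$L_k(A+X)>L_{k+1}(A+X)$, so $A+X$ is almost surely $k$-dominated. Since
domination is open, we may replace $X$ by a long Fourier sum.
\end{proof}

\section{Robustly trivial filtrations}

Let $m\ge2$. Let $U,V$ be unitary $m\times m$ matrices with $UV=\zeta VU$,
where $\zeta$ is a {\it primitive} $m$-th root of unity. A {\bf Heisenberg
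cocycle} is one of the form
\begin{equation}\label{heis}
\phi(x)B(x+\alpha)^{-1}VB(x),
\end{equation}
where $\phi:\R\to\C^*$ and $B:\R\to\GL(m,\C)$ are smooth,
$\phi(x+1)=\zeta\phi(x)$ and $B(x+1)=UB(x)$. This expression is $1$-periodic.
Its determinant has the same winding number as $\phi^m$, which is coprime to
$m$.\footnote{These cocycles are analogous to the stable bundles on an
elliptic curve, whose rank and degree are coprime; compare \cite{At}.}

For example, take $B=\mathrm{diag}(e^{2\pi ijx/m})_{0\le j<m}$ and
$\phi=e^{2\pi ix/m}$, and let $V$ be the cyclic shift. Up to a constant factor
and a constant diagonal conjugacy, which can be absorbed in $\phi$ and $B$,
this gives \eqref{model}. So $S$ is a Heisenberg cocycle.

\begin{thm}\label{thm-heis}
Let $\cU\subset C^\infty(\T,\GL(m,\C))$ be a nonempty open set of cocycles with
trivial Oseledets filtration. Then $\cU$ contains a Heisenberg cocycle.
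\end{thm}

The proof rests on a dichotomy. Large iterates produce an almost invariant
subbundle, and small iterates produce an almost invariant metric.

Note first that {\it no $A\in\cU$ preserves a smooth subbundle of rank
strictly between $0$ and $m$}. Indeed, let $P$ be the orthogonal projection on
such a subbundle. Replacing $A$ by $A(1+\epsilon P)$ shifts the exponents on
the subbundle and leaves those on the quotient unchanged.

Fix a trigonometric polynomial $A\in\cU$, and $h>0$ such that
$A(\cdot+it)\in\cU$ for $|t|\le h$. Let $\phi$ be a holomorphic $m$-th root of
$\det A$ on the strip $|\im z|\le h$ in $\C$. Then $\phi(z+1)=\zeta\phi(z)$ for
some $\zeta$ with $\zeta^m=1$. Put $D=A/\phi$. Its iterates have determinant
one, so $\|D_n^{-1}\|\le\|D_n\|^{m-1}$ and $\|\Lambda^jD_n\|\ge1$. These norms
are $1$-periodic. Let
$$
g_n(t)=\sup_{|\im z|\le t}\ln\|D_n(z)\| .
$$
By \eqref{upper}, applied to $A/|\phi|$ at heights $\pm h$, and the maximum
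principle, $g_n(h)/n\to0$. So we can choose $K_0=K_0(q)$ and $K_1=K_1(q)$ with
$$
\ln q+\max_{n\le q}g_n(h)=o(K_0),\qquad K_0=o(K_1),\qquad K_1=o(q).
$$
Put $N=\lfloor e^{K_1}\rfloor$.

\begin{lemma}\label{lem-growth}
For all large $q$ and all $n\le N$ we have $g_n(h/2)\le K_0$.
\end{lemma}

\begin{proof}
Suppose that for infinitely many $q$ this fails for some $n\le N$. Divide
$[h/2,h]$ into $\lceil2K_1\rceil$ intervals of equal length $\Delta$, and note
that $q\Delta\to\infty$. Since $g_n(h)=O(N)$, the function $g_n$ cannot double
on all of them. So one of them, $[t_0,t_0+\Delta]$, satisfies
$$
K:=g_n(t_0)\ge K_0,\qquad g_n(t_0+\Delta)\le2K .
$$
The supremum $K$ is attained at a height $t_1\in\{t_0,-t_0\}$.

Let $u_j=\ln\|\Lambda^jD_n\|$ and $b_j=\max_xu_j(x+it_1)$. The function
$t\mapsto\max_xu_j(x+it)$ is convex, and takes values in $[0,2mK]$ for
$|t-t_1|\le\Delta$. Hence
\begin{equation}\label{above}
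u_j(z)\le b_j+o(K)\qquad\text{for }|\im z-t_1|\le30/q .
\end{equation}
The identity $D_n(z+l\alpha)D_l(z)=D_l(z+n\alpha)D_n(z)$ gives
\begin{equation}\label{almost}
u_j(z+l\alpha)=u_j(z)+o(K)\qquad\text{for }0\le l\le q .
\end{equation}
In particular there are points $z_j$ with $\im z_j=t_1$, $|\re z_j|\le2/q$ and
$u_j(z_j)\ge b_j-o(K)$.

We use Cartan's estimate \cite[Ch.~I, Theorem 11]{L}: if $f$ is holomorphic and
$|f|\le e^M|f(z_0)|$ on $|z-z_0|\le2eR$, then $|f|\ge e^{-C(\eta)M}|f(z_0)|$ on
$|z-z_0|\le R$, outside discs whose radii add up to at most $4\eta R$. For
$0<j<m$, apply it to a matrix coefficient of $\Lambda^jD_n$ that realizes the
norm at $z_0=z_j$, with $R=5/q$ and $\eta=1/(40m)$. By \eqref{above},
$M=o(K)$. The diameters of all the exceptional discs add up to less than
$1/q$. So for some $t$ with $|t-t_1|\le1/q$, the segment $[-2/q,2/q]+it$ misses
them. By \eqref{almost},
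\begin{equation}\label{flat}
u_j(x+it)=b_j+o(K)\qquad\text{for all $x$ and $j$}.
\end{equation}

We have $\sum_{0<j<m}(2b_j-b_{j-1}-b_{j+1})=b_1+b_{m-1}\ge K$. So for some $j$
the singular values of $D_n(x+it)$ satisfy $\sigma_j/\sigma_{j+1}\ge e^{K/m}$
for all $x$. Let $P(x)$ be the orthogonal projection on the span of the first
$j$ right singular vectors. It is smooth and $1$-periodic. If $v\in\ker P(x)$
is a unit vector and $z=x+it$, then
$$
\sigma_j(D_n(z+\alpha))\,\|P(x+\alpha)D(z)v\|\le\|D_{n+1}(z)v\|
\le C\sigma_{j+1}(D_n(z)).
$$
Also $\sigma_j(D_n(z+\alpha))\ge\sigma_j(D_n(z))/C$. Thus
$$
R(x):=P(x+\alpha)A(x+it)(1-P(x))=O(e^{-K/m}).
$$

Next we bound derivatives. Let $Q(x)=\Lambda^jD_n(x+it)$. By \eqref{above} and
Cauchy's estimate on discs of radius $1/q$, each derivative of $Q$ is at most
$e^{b_j+o(K)}$. By \eqref{flat}, each $C^\nu$ norm of $Q^*Q/\tr Q^*Q$ is at
most $e^{o(K)}$. This matrix is $o(1)$-close to a rank one projection, and its
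top spectral projection is $\Lambda^jP$. Since $P\mapsto\Lambda^jP$ embeds the
Grassmannian, $P$ is a fixed smooth function of $Q^*Q/\tr Q^*Q$. Hence
$\|R\|_{C^\nu}\le e^{o(K)}$ for each $\nu$.

By interpolation with the $C^0$ bound, $R\to0$ in $C^\infty$. The cocycles
$A(\cdot+it)$, $|t|\le h$, form a compact subset of $\cU$, so eventually
$A(\cdot+it)-R\in\cU$. But this cocycle preserves $\ker P$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-heis}]
On $|\im z|\le h/2$ consider the $1$-periodic metric
$H=\frac1N\sum_{0\le n<N}D_n^*D_n$. By Lemma~\ref{lem-growth},
$\|H^{\pm1}\|\le N^{o(1)}$, and
\begin{equation}\label{metric}
D(z)^*H(z+\alpha)D(z)-H(z)=\tfrac1N\big(D_N(z)^*D_N(z)-1\big)=O(N^{-1+o(1)}).
\end{equation}

Given a holomorphic bundle over a compact Riemann surface with nonempty
boundary, any smooth Hermitian metric on the boundary extends to a flat metric
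\cite[Theorem 1]{D}. Apply this to the boundary values of $H$ on the annulus
$\{|\im z|\le h/2\}/\Z$. A parallel orthonormal frame on the strip is
holomorphic. So the extension is $B^*B$, where $B$ is holomorphic and
invertible, and $B(z+1)=U_0B(z)$ for a constant unitary $U_0$.

Let $G(z)=B(z+\alpha)D(z)B(z)^{-1}$. The norms of $B^{\pm1}$ and $G^{\pm1}$ are
periodic and subharmonic. By \eqref{metric} and the maximum principle,
$$
\|B^{\pm1}\|\le N^{o(1)},\qquad\|G^{\pm1}\|\le1+N^{-1/2}
$$
on the whole strip. In particular $\tr G^*G=m+O(N^{-1/2})$. Parseval's identity
on circles of radius $h/4$ about real points then shows that each derivative
of $G$ is $O(N^{-1/4})$ on $\R$. So there is a unitary $V_0$ with
$G=V_0+O(N^{-1/4})$ in each $C^\nu[0,1]$. From
$G(z+1)=\zeta^{-1}U_0G(z)U_0^{-1}$ we get
$$
U_0V_0-\zeta V_0U_0=O(N^{-1/4}).
$$
By the \L ojasiewicz inequality on the compact real algebraic set $U(m)^2$,
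there are unitary $U,V$ within $O(N^{-c})$ of $U_0,V_0$ with $UV=\zeta VU$.
Here $0<c\le1/4$ does not depend on $q$.

Fix a smooth compactly supported $\psi$ with $\sum_l\psi(x-l)=1$, and put
$\chi(x)=\sum_l\psi(x-l)U^lU_0^{-l}$. Then $\chi(x+1)=U\chi(x)U_0^{-1}$, and
$\chi=1+O(N^{-c})$ in each $C^\nu[0,2]$. So $\tilde B=\chi B$ is invertible and
satisfies $\tilde B(x+1)=U\tilde B(x)$. The cocycle
$$
\tilde A(x)=\phi(x)\tilde B(x+\alpha)^{-1}V\tilde B(x)
$$
differs from $A$ by at most $N^{-c+o(1)}$ in each $C^\nu$. Hence
$\tilde A\in\cU$ for large $q$.

It remains to see that $\zeta$ is primitive. If it had order $m'<m$, then $U$
and $V^{m'}$ would commute and have a common eigenvector $v$. The span $E$ of
$v,Vv,\dots,V^{m'-1}v$ would be invariant under $U$ and $V$. Then $\tilde A$
would preserve the subbundle $\tilde B(x)^{-1}E$, which is impossible.
\end{proof}

\section{Resonances and splitting}

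Fix a Heisenberg cocycle \eqref{heis}. Let $\cA$ be the algebra of continuous
matrix functions on $\R$ with $G(x+1)=UG(x)U^{-1}$. It carries the
automorphism
$$
(TG)(x)=V^{-1}G(x+\alpha)V .
$$
The formula $A^G(x)=\phi(x)B(x+\alpha)^{-1}VG(x)B(x)$ identifies $\cA$ with the
space of all $m\times m$ cocycles, and respects each $C^r$ topology. Up to the
common summand $\int_0^1\ln|\phi|$, the exponents of $A^G$ are those of the
products $T^{n-1}G\cdots TG\cdot G$. They do not change if $G$ is replaced by
$(T\Gamma)G\Gamma^{-1}$, with $\Gamma\in\cA$ invertible.

The matrices $U^aV^b$, $0\le a,b<m$, are eigenvectors of conjugation by $U$ and
by $V$, with distinct pairs of eigenvalues. So they form an orthogonal basis,
and $U^m,V^m$ are scalars. For $j\in\Z$ and $l\in\Z/m\Z$ put
$$
W_{j,l}(x)=e^{2\pi ijx/m}U^aV^b,\qquad\text{where }
\zeta^a=e^{-2\pi il/m},\quad\zeta^b=e^{2\pi ij/m}.
$$
These functions form an orthonormal basis of $\cA$ for the inner product
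$\frac1m\int_0^1\tr F^*G$. A product of two of them is a unimodular multiple of
a third, with the indices added. We have $W_{0,0}=1$ and
\begin{equation}\label{eigen}
TW_{j,l}=e^{2\pi i(j\alpha-l)/m}W_{j,l}.
\end{equation}

\begin{lemma}\label{lem-split}
Let $\alpha$ and $r$ be as in Theorem~\ref{thm-arith}{\rm(a)}. Then every
Heisenberg cocycle is a $C^r$ limit of smooth cocycles with nontrivial
Oseledets filtration.
\end{lemma}

\begin{proof}
We may assume $r<\infty$. Put $\theta=|q\alpha-p|/m$, and choose
$W=W_{q,p}^{\pm1}$ so that $TW=e^{2\pi i\theta}W$. Since $pq'-p'q=\pm1$, the
commutator of $W$ and $W_{q',p'}$ is a primitive $m$-th root of unity. So some
power $Z=W_{q',p'}^b$, $0<b<m$, satisfies
$$
WZ=e^{-2\pi i/m}ZW,\qquad TZ=e^{2\pi i\theta'}Z,\qquad|\theta'|\le m\theta .
$$
For a $1$-periodic function $f$, let $f[W]\in\cA$ act as $f(y)$ on the
eigenspace of $W$ with eigenvalue $e^{2\pi iy}$. Then
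$$
T(f[W])=f(\cdot+\theta)[W],\qquad f[W]Z=Z\,f(\cdot-\tfrac1m)[W].
$$
The eigenspaces do not depend on $x$, so
$\|f[W]\|_{C^r}\le Cq^r\|f\|_{C^{\lceil r\rceil}}$.

Fix a smooth $\chi\ge0$ supported in $|y|<1/(4m)$, with $\int\chi=4$. Put
$$
E=Z\,f[W],\qquad\text{where }
f(y)=\theta\chi(y)e^{-2\pi i\theta'y/\theta}\ \text{ for }|y|\le\tfrac12 .
$$
We claim that $A^{1+E}$ has nontrivial filtration for large $q$. Fix $x$, and a
unit eigenvector $v_0$ of $W(x)$ with eigenvalue $e^{2\pi iy_0}$. For $j\in\Z$
the vector $v_j=Z(x)^jv_0$ has eigenvalue $e^{2\pi iy_j}$, where $y_j=y_0-j/m$.
Any $m$ consecutive $v_j$ form an orthonormal basis, and
$$
T^nE(x)=\sum_{j\in\Z}\theta\chi(y_j+n\theta)\,e^{-2\pi i\theta'y_j/\theta}\,
v_{j+1}v_j^* .
$$
For each $n$ at most one term is nonzero, and the indices $j$ occur in
increasing order as $n$ grows. Since $(v_{j+1}v_j^*)^2=0$, the factors $1+T^nE$
belonging to a given $j$ multiply to $1+c_jv_{j+1}v_j^*$, where
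$$
|c_j|=\theta\sum_n\chi(y_j+n\theta)\ge3 .
$$
Suppose that the largest coordinate of a vector is along $v_j$. Then the
largest coordinate of its image under this matrix is along $v_{j+1}$, and is at
least twice as large. So the products grow exponentially. As $\det(1+E)=1$,
the claim follows.

Now we conjugate $1+E$ close to the identity. Let $\Gamma=g[W]$ with
$g(y)=e^{K\cos2\pi y}$, where $0\le K\le1/\theta$. Put
$$
G=(T\Gamma)(1+E)\Gamma^{-1}
=\frac{g(\cdot+\theta)}g[W]\,\Big(1+Z\,\frac{fg(\cdot-1/m)}g[W]\Big).
$$
On the support of $f$ we have $\cos2\pi(y-1/m)-\cos2\pi y\le-2c$, with
$c=c(m)>0$. Since $\theta<1/q'$, the two factors of $G$ are
$$
1+O(Kq^r/q')\qquad\text{and}\qquad1+O\big((q')^{r-1}e^{-cK}\big)
$$
in $C^r$. It remains to make both errors tend to zero along a subsequence.

For $r<1$ take $K=0$. For $r=1$ the ratio $q'/q$ is unbounded, and we take
$K=\sqrt{q'/q}$. For $r>1$ take $K=(r/c)\ln q'$. The hypothesis gives
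$q^r\ln q/q'\to0$ along a subsequence. Along it also $q^r\ln q'/q'\to0$, as one
sees by treating $q'\le q^{r+1}$ and $q'>q^{r+1}$ separately.
\end{proof}

\section{Small divisors and rigidity}

We keep the notation of the previous section, and assume that $\alpha$, $\tau$
and $r<\infty$ are as in Theorem~\ref{thm-arith}(b). Necessarily $\tau\ge1$.
Constants depend only on $\alpha,\tau,r,m$. In this section subscripts do not
denote iterates.

\begin{thm}\label{thm-rigid}
There is $\epsilon>0$ with the following property. If $F$ is a finite linear
combination of the $W_{j,l}$ and $\|F\|_{C^r}\le\epsilon$, then
$(1+F)\Phi=\mu\,T\Phi$ for some invertible $\Phi\in\cA$ and some $\mu\in\C^*$.
In particular $A^{1+F}$ has trivial Oseledets filtration.
\end{thm}

For $F=\sum f_{j,l}W_{j,l}$, let $|F|_{1,h}$ and $|F|_{2,h}$ be the $\ell^1$
and $\ell^2$ norms of the sequence $f_{j,l}e^{2\pi h|j|/m}$. The first is an
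algebra norm, and it bounds $\|F(z)\|$ for $|\im z|\le h$. The second satisfies
$$
|FY|_{2,h},\ |YF|_{2,h}\le|F|_{2,h}|Y|_{1,h},\qquad
|F|_{2,h}^2\le\sum_\pm\int_0^1\|F(x\pm ih)\|^2dx .
$$

Let $Y=\cL F$ be the solution of $TY-Y=F-f_{0,0}$ with no constant term. For
$N\ge1$, the eigenvalues \eqref{eigen} with $|j|\le N$ are
$cN^{-\tau}$-separated. So, as in \cite{R},
\begin{equation}\label{divisors}
\sum_{|j|\le N,\ (j,l)\ne(0,0)}\big|e^{2\pi i(j\alpha-l)/m}-1\big|^{-2}
\le CN^{2\tau}.
\end{equation}
By Cauchy--Schwarz, $|\cL F|_{1,h'}\le C(h-h')^{-\tau}|F|_{2,h}$ for
$0\le h'<h\le1$.

\begin{lemma}\label{lem-kam}
There is $c_0>0$ with the following property. If $0<h\le1$ and
$\delta:=h^{-\tau}|F|_{2,h}\le c_0$, then $(1+F)\Gamma=\lambda\,T\Gamma$ for
some $\Gamma\in\cA$ and $\lambda\in\C$ with
$$
|\Gamma-1-\cL F|_{1,3h/4}\le C\delta^2,\qquad|\lambda-1|\le Ch^\tau\delta .
$$
\end{lemma}

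\begin{proof}
With $Y=\cL F$ and $f=f_{0,0}$ we have
$$
(1+F)(1+Y)=(1+f)(1+TY)(1+F^+),
$$
where $F^+=(1+f)^{-1}(1+TY)^{-1}(FY-f\,TY)$. Iterate this step on the strips
$h_\nu=h(3+2^{-\nu})/4$, starting from $F_0=F$, and put
$\delta_\nu=h^{-\tau}|F_\nu|_{2,h_\nu}$. Then
$$
|Y_\nu|_{1,h_{\nu+1}}\le C2^{\nu\tau}\delta_\nu,\qquad
\delta_{\nu+1}\le C2^{\nu\tau}\delta_\nu^2 .
$$
For small $c_0$, induction gives $\delta_{\nu+1}\le4^{-\tau}\delta_\nu$. Hence
$\sum_{\nu\ge1}|Y_\nu|_{1,3h/4}\le C\delta_1\le C\delta^2$. Take
$\Gamma=(1+Y_0)(1+Y_1)\cdots$, and let $\lambda$ be the product of the scalar
factors.
\end{proof}

We will apply this lemma once at each dyadic scale. For $r=\tau$ we only know
that the sizes of the conjugacies are square summable, which does not bound
their product uniformly. The next lemma bounds it in $L^8$.

\begin{lemma}\label{lem-mart}
There are $c_1,C_1>0$, independent of $N$, with the following property. Let
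$G_1,\dots,G_N\in\cA$, put $\delta_n=2^{n\tau}|G_n|_{2,2^{-n}}$, and suppose
that $\sum\delta_n^2\le c_1$. Let $\Gamma_n$ be given by Lemma~\ref{lem-kam}
for $G_n$ and $h=2^{-n}$. Put $\Phi_n=\Gamma_1\cdots\Gamma_n$, with $\Phi_0=1$,
and
$$
\Omega(x)=\max_{0\le n\le N}\ \max_{|t|\le2^{-n-1}}\ \max_\pm
\|\Phi_n(x+it)^{\pm1}\| .
$$
Then $\|\Omega\|_{L^8(\T)}\le C_1$.
\end{lemma}

\begin{proof}
Let $\eta_n=\sum_\nu(3/4)^{|n-\nu|}\delta_\nu$, so that
$\sum\eta_n^2\le Cc_1$. The logarithmic derivatives $D_n=\Phi_n^{-1}\Phi_n'$
satisfy $D_n=\Gamma_n^{-1}D_{n-1}\Gamma_n+\Gamma_n^{-1}\Gamma_n'$. For small
$c_1$, this gives $\|D_n\|\le\frac32\|D_{n-1}\|+C2^n\delta_n$ on
$|\im z|\le2^{-n-1}$. Hence on that strip
\begin{equation}\label{logder}
\|D_n\|\le C2^n\eta_n .
\end{equation}
By Gronwall's inequality, it is therefore enough to treat $t=0$.

On the real line put $\rho_n=\tr\Phi_n^*\Phi_n$ and $P_n=\Phi_n^*\Phi_n/\rho_n$.
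Then $\|P_n\|\le1$ and $\|P_n-P_{n-1}\|\le C\delta_n$. Moreover
$$
P_n'=D_n^*P_n+P_nD_n-2\re\tr(P_nD_n)P_n .
$$
So \eqref{logder} and Cauchy's estimate give
$\|\partial^sP_n\|\le C2^{ns}\eta_n$ for $s=1,2$. With $Y_n=\cL G_n$ we have
$\Gamma_n=1+Y_n+O(\delta_n^2)$, and thus
\begin{equation}\label{incr}
\ln\rho_n-\ln\rho_{n-1}=2\re\tr(P_{n-1}Y_n)+O(\delta_n^2).
\end{equation}

Split $Y_n=\sum_{a=0}^nY_{n,a}$ according to the frequency $j$. The term $a=0$
has $j=0$, the terms $0<a<n$ have $2^{a-1}\le|j|<2^a$, and the term $a=n$ has
$|j|\ge2^{n-1}$. By \eqref{divisors} and $\tau\ge1$, we have
$\|Y_{n,0}\|\le C2^{-n}\delta_n$ and
$$
\|\partial^sY_{n,a}\|\le C2^{as}2^{a-n}\delta_n\qquad(a\ge1,\ s=-1,0,1),
$$
where $\partial^{-1}$ is the termwise primitive. So
$Z_a=\sum_{n=a}^NY_{n,a}$ satisfies $\|\partial^sZ_a\|\le C2^{as}\eta_a$ for
the same $a$ and $s$.

Sum \eqref{incr} over the first $n$ steps. The terms $Y_{\nu,0}$ contribute
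$O(1)$. Replacing $P_{\nu-1}$ by $P_{a-1}$ in front of each remaining
$Y_{\nu,a}$ costs at most
$$
C\sum_{a\le b<\nu}2^{a-\nu}\delta_b\delta_\nu
\le C\sum_{b<\nu}2^{b-\nu}\delta_b\delta_\nu=O(1).
$$
Adding the terms $Y_{\nu,a}$ with $a\le n<\nu$ also costs $O(1)$. Hence
$$
\ln\rho_n=\sum_{a=1}^n2\re\tr(P_{a-1}Z_a)+O(1).
$$
Consider the $1$-periodic functions $g_a=2\re\tr(P_{a-1}\partial^{-1}Z_a)$.
They satisfy $|\partial^sg_a|\le C2^{a(s-1)}\eta_a$ for $s=0,1,2$, and $g_a'$
differs from the $a$-th summand above by $O(\eta_a^2)$. Therefore
$\ln\rho_n=\sum_{a\le n}g_a'+O(1)$.

Let $E_\nu$ denote averaging over the dyadic intervals of length $2^{-\nu}$.
The bounds on $g_a$ and $g_a''$ give
$$
|E_\nu g_a'|\le C2^{\nu-a}\eta_a,\qquad|g_a'-E_\nu g_a'|\le C2^{a-\nu}\eta_a .
$$
So the martingale $M_\nu=E_\nu\sum_{a\le N}g_a'$ satisfies $M_0=0$ and
$\ln\rho_n=M_n+O(1)$. Its increments are bounded by the square summable
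sequence $C\sum_a2^{-|a-\nu|}\eta_a$. By the Azuma--Hoeffding bound on
exponential moments and Doob's inequality, $\int_0^1\max_ne^{4M_n}\le C$. This
bounds $\max_n\|\Phi_n\|$ in $L^8$.

The same argument applies to $(\Phi_n^*)^{-1}$. It is the product, in the same
order, of factors $1-Y_\nu^*+O(\delta_\nu^2)$, and its logarithmic derivative
is $-D_n^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-rigid}]
Fix a smooth $\chi$ supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$.
Write $F=\sum_{n\ge1}F_n$, where $F_1+\dots+F_n$ is obtained from $F$ by the
Fourier multiplier $\chi(2^{-n}j)$. This sum is finite. For $n\ge2$, the
function $F_n(\cdot\pm i2^{-n})$ is obtained from $F$ by a multiplier
$\psi_\pm(2^{-n}j)$, with fixed $\psi_\pm\in C_c^\infty(\R\setminus\{0\})$. Put
$$
\Sigma(x)=\Big(\sum_n\sum_\pm4^{n\tau}\|F_n(x\pm i2^{-n})\|^2\Big)^{1/2}.
$$
Then $\|\Sigma\|_{L^4}\le C\epsilon$. For $r>\tau$ this follows from
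$\|F_n(x\pm i2^{-n})\|\le C2^{-nr}\epsilon$. For integer $r=\tau$ it is the
Littlewood--Paley inequality for $\partial^rF$ on $\R/m\Z$, with the
multipliers $\xi^{-r}\psi_\pm(\xi)$.

Starting from $\Phi_0=1$ and $\mu_0=1$, we construct $\Phi_n$ and $\mu_n$ with
\begin{equation}\label{conj}
(1+F_1+\dots+F_n)\Phi_n=\mu_n\,T\Phi_n .
\end{equation}
At step $n$ put
$$
G_n=\mu_{n-1}^{-1}(T\Phi_{n-1})^{-1}F_n\Phi_{n-1},\qquad
\delta_n=2^{n\tau}|G_n|_{2,2^{-n}} .
$$
If $\delta_n\le c_0$, Lemma~\ref{lem-kam} gives $\Gamma_n$ and $\lambda_n$.
Then \eqref{conj} holds with $\Phi_n=\Phi_{n-1}\Gamma_n$ and
$\mu_n=\mu_{n-1}\lambda_n$.

Suppose that $N$ steps have been made, with $\sum_{n\le N}\delta_n^2\le c_1$.
We may assume that $c_1\le c_0^2$, and that $c_1$ is so small that this forces
$|\mu_n|\ge1/2$ for $n\le N$. By Lemma~\ref{lem-mart} and H\"older's
inequality,
$$
\sum_{n\le N+1}\delta_n^2
\le C\int_0^1\Omega(x+\alpha)^2\,\Omega(x)^2\,\Sigma(x)^2dx
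\le CC_1^4\epsilon^2 .
$$
This is at most $c_1$ if $\epsilon$ is small, independently of $N$. So the
construction continues until $F$ is exhausted.
\end{proof}

\section{Density of domination}

We can now complete the proofs of the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm-arith}]
(a) By Theorem~\ref{thm-heis} and Lemma~\ref{lem-split}, for each $m\ge2$ the
cocycles with nontrivial filtration are $C^r$-dense in
$C^\infty(\T,\GL(m,\C))$.

Let $\cU\subset C^r$ be open and nonempty. Choose $A\in\cU$ that is
$k$-dominated for the largest possible number of indices $k$. By openness of
domination and Lemma~\ref{lem-inv}, we may take $A$ to be an invertible
trigonometric polynomial. The bundles of its finest dominated splitting are
analytic \cite[Theorem 6.1]{AJS}, and complex bundles over the circle are
trivial. So $A$ is smoothly conjugate to a block diagonal cocycle.

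Suppose that some block has size $m\ge2$. A $C^r$-small smooth perturbation of
this block creates a gap $L_k>L_{k+1}$ at an index $k$ where $A$ is not
dominated. By Theorem~\ref{thm-gap}, a further small perturbation is
$k$-dominated. The previous dominations persist, and this contradicts the
choice of $A$. Hence $A$ is totally dominated.

(b) We may assume $r<\infty$. Use the coordinates $A^G$ attached to the
Heisenberg cocycle $S$, and let $\epsilon$ be as in Theorem~\ref{thm-rigid}.
Suppose that $A^{1+F}$ has nontrivial filtration for some $F$ with
$\|F\|_{C^r}<\epsilon$. Since $r\ge1$, Theorem~\ref{thm-gap} allows us to
assume that $A^{1+F}$ is $k$-dominated for some $k$. The Fej\'er means of $F$
on $\R/m\Z$ lie in $\cA$, obey the same bound, and converge uniformly to $F$.
So one of them also gives a $k$-dominated cocycle, contrary to
Theorem~\ref{thm-rigid}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-sl}]
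Near a smooth $\SL(2,\C)$-cocycle the determinant has winding number zero, so
no nearby cocycle is Heisenberg. By Theorem~\ref{thm-heis} there are cocycles
with $L_1>L_2$ arbitrarily close to it in $C^\infty$. By
Theorem~\ref{thm-gap} there are also $1$-dominated ones. Dividing by the square
root of the determinant gives uniformly hyperbolic $\SL(2,\C)$-cocycles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
There is nothing to prove for $d=1$. For $\cB=C^r$ with $r<1$, use
Theorem~\ref{thm-arith}(a). In all other cases Theorem~\ref{thm-gap} applies to
every element of $\cB$. Let $\cD_k\subset\cB$ be the open set of $k$-dominated
cocycles, and put
$$
\cV=\cB\setminus\bigcup_{k=1}^{d-1}\partial\cD_k .
$$
The boundary of an open set is closed and nowhere dense, so $\cV$ is open and
dense. If $A\in\cV$ and $L_k(A)>L_{k+1}(A)$, then $A\in\overline{\cD_k}$ by
Theorem~\ref{thm-gap}, and hence $A\in\cD_k$. So on $\cV$ the gaps occur
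exactly at the indices of domination, and these are locally constant.
\end{proof}

\appendix

\section{A rough cocycle far from domination}\label{app}

Let $d=2$ and $0<\theta\le1/10$. We construct $A\in C^{0,\theta}$ with
$L_1>L_2$ such that no cocycle $C^{0,\theta}$-close to $A$ is $1$-dominated.

Let $b$ be a large integer and $\lambda=b^{-\theta}$. The unit ball of the
$2\times2$ complex matrices has real dimension $8$. So it contains a
$\lambda/2$-dense loop $\gamma$, parametrized by $\T$, with Lipschitz constant
$O(\lambda^{-7})$. The Weierstrass series
$f(x)=\sum_{n\ge1}\lambda^n\gamma(b^nx)$ belongs to $C^{0,\theta}$. We claim
that $f+X$ vanishes somewhere in $[0,2/b]$ whenever
$\|X\|_{C^{0,\theta}}\le\lambda/4$.

Let $f_n=X+\sum_{1\le j<n}\lambda^j\gamma(b^j\,\cdot)$ and $x_1=0$. Suppose that
$\|f_n(x_n)\|\le\lambda^n$, as is the case for $n=1$. Choose
$x_{n+1}\in[x_n,x_n+b^{-n}]$ with
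$$
\|f_n(x_n)+\lambda^n\gamma(b^nx_{n+1})\|\le\lambda^{n+1}/2 .
$$
On this interval $f_n$ varies by at most
$\lambda^{n+1}(\frac14+O(\lambda^{-9}/b))\le\lambda^{n+1}/2$. So
$\|f_{n+1}(x_{n+1})\|\le\lambda^{n+1}$. The limit of the $x_n$ is a zero of
$f+X$.

Let $\chi$ be smooth, equal to $1$ on $[0,1/2]$, and equal to $0$ on some
interval. Put $A=\chi f+\mathrm{diag}(\mu,0)$. Then $\det A$ vanishes on an
interval, so $L_2=-\infty$. The exponent $L_1$ is subharmonic in $\mu$, and it
is finite for large $\mu$, where $A$ is dominated. Hence it is finite for
almost every $\mu$. For such a $\mu$ with $|\mu|<\lambda/4$, every cocycle near
$A$ in $C^{0,\theta}$ vanishes at some point, and so is not $1$-dominated.

\begin{thebibliography}{ABD}

\bibitem[AM]{AM} M. Aizenman, S. Molchanov, {\sl Localization at large disorder
and at extreme energies: an elementary derivation}, Comm. Math. Phys.
{\bf 157}, 245--278 (1993).

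\bibitem[At]{At} M. F. Atiyah, {\sl Vector bundles over an elliptic curve},
Proc. London Math. Soc. {\bf 7}, 414--452 (1957).

\bibitem[Av1]{Av1} A. Avila, {\sl Global theory of one-frequency Schr\"odinger
operators}, Acta Math. {\bf 215}, 1--54 (2015).

\bibitem[Av2]{Av2} A. Avila, {\sl Density of positive Lyapunov exponents for
$\SL(2,\R)$-cocycles}, J. Amer. Math. Soc. {\bf 24}, 999--1014 (2011).

\bibitem[ABD]{ABD} A. Avila, J. Bochi, D. Damanik, {\sl Cantor spectrum for
Schr\"odinger operators with potentials arising from generalized skew-shifts},
Duke Math. J. {\bf 146}, 253--280 (2009).

\bibitem[AJS]{AJS} A. Avila, S. Jitomirskaya, C. Sadel, {\sl Complex
one-frequency cocycles}, J. Eur. Math. Soc. {\bf 16}, 1915--1935 (2014).

\bibitem[Bo]{Bo} J. Bochi, {\sl Cocycles of isometries and denseness of
domination}, arXiv:1408.3859.

\bibitem[BG]{BG} J. Bochi, N. Gourmelon, {\sl Some characterizations of
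domination}, Math. Z. {\bf 263}, 221--231 (2009).

\bibitem[BN]{BN} J. Bochi, A. Navas, {\sl Almost reduction and perturbation of
matrix cocycles}, arXiv:1301.5464.

\bibitem[BV]{BV} J. Bochi, M. Viana, {\sl The Lyapunov exponents of generic
volume-preserving and symplectic maps}, Ann. of Math. {\bf 161}, 1423--1485
(2005).

\bibitem[D]{D} S. K. Donaldson, {\sl Boundary value problems for Yang--Mills
fields}, J. Geom. Phys. {\bf 8}, 89--122 (1992).

\bibitem[DK]{DK} P. Duarte, S. Klein, {\sl Topological obstructions to
dominated splitting for ergodic translations on the higher dimensional torus},
arXiv:1704.03036.

\bibitem[F]{F} A. Furman, {\sl On the multiplicative ergodic theorem for
uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 33},
797--815 (1997).

\bibitem[H]{H} M. Herman, {\sl Une m\'ethode pour minorer les exposants de
Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme
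d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv.
{\bf 58}, 453--502 (1983).

\bibitem[HSY]{HSY} B. Hunt, T. Sauer, J. Yorke, {\sl Prevalence: a
translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull.
Amer. Math. Soc. {\bf 27}, 217--238 (1992).

\bibitem[IM]{IM} {\sl Invariant metrics and almost reducibility of analytic
matrix cocycles}, preprint, arXiv:2612.42696.

\bibitem[L]{L} B. Ya. Levin, {\sl Distribution of zeros of entire functions},
Transl. Math. Monographs {\bf 5}, Amer. Math. Soc., 1980.

\bibitem[M]{M} R. Ma\~n\'e, {\sl Oseledec's theorem from the generic
viewpoint}, Proc. Internat. Congress Math. (Warsaw, 1983), Vol.~2.

\bibitem[R]{R} H. R\"ussmann, {\sl On optimal estimates for the solutions of
linear difference equations on the circle}, Celestial Mech. {\bf 14}, 33--37
(1976).

\bibitem[WX]{WX} Y. Wang, J. Xu, {\sl Genericity and prevalence of Cantor
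spectrum for all irrational frequencies and nonzero couplings}, preprint,
arXiv:2612.47988.

\bibitem[WY]{WY} Y. Wang, J. You, {\sl Examples of discontinuity of Lyapunov
exponent in smooth quasiperiodic cocycles}, Duke Math. J. {\bf 162},
2363--2412 (2013).

\bibitem[Z]{Z} E. Zehnder, {\sl Generalized implicit function theorems with
applications to some small divisor problems, I}, Comm. Pure Appl. Math.
{\bf 28}, 91--140 (1975).

\end{thebibliography}
\end{document}
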